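\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\frakm}{{\mathfrak m}}
\newcommand{\ord}{{\operatorname{ord}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}[definition]{Remark}

\begin{document}
\title[The existence problem for Pl\"ucker curves]{Cusps of plane curves and the existence problem for Pl\"ucker's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost every solution of Pl\"ucker's equations, ordered by the size of the degree, class and genus, is realized by a complex plane curve which, together with its dual, has only nodes and ordinary cusps. This includes the solutions for which a count of parameters predicts that no curve exists. As a consequence, the classical upper bounds for the number of cusps of a curve of degree $d$ and genus $g$ are asymptotically attained if and only if $g=o(d^2)$.
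\end{abstract}

\maketitle

\section*{Introduction}
An irreducible complex plane curve is called a Pl\"ucker curve if both it and its dual have only nodes and ordinary cusps. Pl\"ucker's formulas express the numbers of its nodes, cusps, bitangents and flexes through the degree $d$, the class $d^*$ and the geometric genus $g$. The question of which triples $(d,d^*,g)$ occur, and in particular of how many cusps a curve can have, was studied by Lefschetz \cite{lef} and Zariski \cite[Ch.~VIII]{zar}; see \cite{grsh} for a survey. The family of curves with given characters has virtual dimension $d+d^*+1-g$. The general existence theorems, obtained by deformation theory \cite{zar}, \cite{grka} or by patchworking \cite{shu}, apply when this number is positive. When it is negative, the examples known to us come in special series, such as branch curves of projections or the coverings of \cite{hir}, \cite{cps}. On the other hand, the restrictions of Bogomolov-Miyaoka-Yau type \cite{lan} only take effect when the genus is comparable to the square of the degree or of the class.

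Our starting point is the program of Grushevsky and Krichever, who in \cite{grkr} relate the cusps of Calogero-Moser curves to the common zeroes of two real-normalized differentials, and propose to apply this to plane curves. This leads one to compare the number of cusps with the genus, and to ask what fraction of their zeroes the two differentials of a plane curve can share.

In this paper we show that they can share almost all of them, and that there is almost no restriction on the number that they share. We realize every solution of Pl\"ucker's equations for which $d$, $d^*$ and $|d-d^*|$ are sufficiently large compared to $\sqrt g$ (theorem \ref{thm:main}). This covers a set of triples of density one, and allows the genus to grow faster than any multiple of $d+d^*$. We also prove an inequality which excludes curves of much larger genus (proposition \ref{prop:upper}). Together these results determine the maximal number of cusps asymptotically whenever $g=o(d^2)$, and show that this is the exact range in which the classical bounds are sharp (corollary \ref{cor:max}). We do not determine the maximum for $g$ comparable to $d^2$, and the superabundant triples with $d$ close to $d^*$ also remain open.

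The proof starts from a rational curve given by the Horn-Kapranov parametrization \cite{kap}. Following Hirano \cite{hir}, we multiply its cusps by a Kummer covering. We then pass to a dual curve; for earlier work on duality and equisingular families see \cite{kush}. Since deformation theory is not available for these curves, we adjust the characters to their exact values by two base changes with prescribed ramification.

\section{Cusps as common zeroes of two differentials}
Throughout the paper a curve is integral and projective over $\CC$, its genus is the geometric genus, and a cusp is an ordinary cusp. We denote the normalization of $X$ by $\widetilde X$, and call $X$ {\em nodal-cuspidal} if it has only nodes and cusps as singularities.

Let $C\subset\PP^2$ be a nodal-cuspidal curve with $\kappa$ cusps, and let $x,y$ be general affine coordinates. The differentials $dx$ and $dy$ on $\widetilde C$ are exact, and in particular real-normalized. Each has $d$ double poles and $2g-2+2d$ zeroes. Their common zeroes are the cusps, and their ratio is a function of degree $d^*$. If the dual curve $C^*$ is also nodal-cuspidal, with $\kappa^*$ cusps, we thus get Pl\"ucker's equations in the form
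\begin{equation}\label{plucker}
 \kappa=2g-2+2d-d^*,\qquad \kappa^*=2g-2+2d^*-d .
\end{equation}
The numbers of nodes of $C$ and $C^*$ are then given by the genus formula. Equations \eqref{plucker} hold for any plane curve other than a line if a branch of multiplicity $\alpha$ is counted as $\alpha-1$ cusps, see \cite{kul}.

\begin{definition}
A {\em Pl\"ucker triple} is a triple of integers $(d,d^*,g)$ with $d,d^*\ge2$ and $g\ge0$ for which the numbers \eqref{plucker} are non-negative. It is {\em realized} if it consists of the degree, class and genus of a Pl\"ucker curve.
\end{definition}
By biduality $(d,d^*,g)$ is realized if and only if $(d^*,d,g)$ is. We can now state the main theorem.

\begin{thm}\label{thm:main}
There is an absolute constant $M$ such that every Pl\"ucker triple satisfying
$$
 \min\bigl(d,\ d^*,\ |d-d^*|\bigr)\ \ge\ M\left(1+\frac{g}{d+d^*}\right)^{14}\sqrt{g+1}
$$
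is realized.
\end{thm}
\begin{rem}
The number of Pl\"ucker triples with $d,d^*,g\le T$ has order $T^3$. For fixed $\varepsilon>0$ and large $T$ the theorem applies to all those with $d,d^*,|d-d^*|\ge\varepsilon T$. Thus the proportion of realized triples tends to $1$. If $d$, $d^*$ and $|d-d^*|$ are comparable, the genus can be as large as a constant times $d^{30/29}$. We have not tried to optimize the exponent.
\end{rem}
Most of the work goes into the following statement, which prescribes the number of common zeroes of $dx$ and $dy$.

\begin{thm}\label{thm:core}
There is an absolute constant $M_0$ with the following property. Let $k\ge1$ be real, and let $g,\kappa,d$ be non-negative integers such that
$$
 \kappa\le\left(2-\frac1k\right)(g+1),\qquad d\ge M_0\,k^{14}\sqrt{g+1}.
$$
Then there exists a Pl\"ucker curve of degree $d$ and genus $g$ with exactly $\kappa$ cusps.
\end{thm}
For comparison, the virtual dimension is negative as soon as $\kappa\ge g+3d$.

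\section{General projections and base change}
We will regard the cusps as singularities of an abstract curve, and choose the plane model last. In this section we collect the tools for doing so.

\begin{definition}
A linear system $V\subset H^0(X,L)$ {\em separates $n$ points} if $V\to H^0(L|_Z)$ is surjective for every subscheme $Z\subset X$ of length at most $n$. A curve has {\em transverse branches} if its singularities are planar, every branch is smooth or a cusp, and distinct branches at a point have distinct tangents.

For $q\in\widetilde X$ let $\alpha_q$ be the multiplicity of the corresponding branch. For a non-zero section $s$ we set
$$
 \beta_q(s):=\max(\ord_q s-\alpha_q,0),\qquad \tau(s):=\sum_{q\in\widetilde X}\beta_q(s).
$$
\end{definition}
Recall that on a curve in projective space the forms of degree $n$ separate $n+1$ points. If a line is tangent to a branch of a plane curve, with characters $(\alpha,\beta)$ as above, then the dual branch has characters $(\beta,\alpha)$. Thus $\tau$ of a line is the multiplicity of the dual curve at the corresponding point.

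It follows that {\em if a plane curve has transverse branches, and $\tau\le2$ for every line, then its dual is nodal-cuspidal} (compare \cite[Lemma 3.1]{doz}). Indeed, a line with $\tau=2$ is either the tangent at a simple flex, which gives a cusp, or is tangent to two branches with $\beta=1$. These two branches are centered at different points, so their duals are smooth and transverse.

\begin{lm}\label{lm:proj}
Let $X$ be a curve with transverse branches, embedded by a linear system $V$. Suppose that the sections with $\tau\ge3$ form a set of codimension at least $3$ in $V$. Then a general plane projection of $X$ has the same degree as $X$, its singularities are those of $X$ together with nodes, and its dual is nodal-cuspidal. The hypothesis holds if $V$ separates three points.
\end{lm}
\begin{proof}
The statement about the singularities of the projection is the usual general projection theorem in characteristic zero, see \cite[IV.3]{har}. Here the centers of projection must also avoid the tangent planes at the singular points, and the cones over $X$ with vertices at these points. A general net in $V$ contains no section with $\tau\ge3$, so the dual is nodal-cuspidal.

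To prove the last assertion, we stratify $V\setminus\{0\}$ by the orders of vanishing $m_q$ at the points over the singularities of $X$, and by the multiplicities of the other zeroes. Let $Z(s)\subset X$ be the subscheme defined by the functions that vanish to order $m_q-1$ at each zero $q$ of $s$ in the smooth locus, and to order $m_q$ on each branch at a singular point. Near a general point $s$ of a component of a stratum the zeroes move holomorphically. Differentiating, we see that every tangent vector to the stratum vanishes on $Z(s)$.

At a smooth point the length of $Z(s)$ is $\beta_q(s)$. At a singular point that contributes $1$ to $\tau(s)$ the length is at least $2$. At a singular point that contributes more, the length is at least $3$: either some branch has $\beta\ge2$, or two branches have $\beta\ge1$, and in the latter case the ideal lies in the square of the maximal ideal. Thus $\tau(s)\ge3$ implies that $Z(s)$ has length at least $3$. If $V$ separates three points, the stratum then has codimension at least $3$.
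\end{proof}

The next lemma allows us to change the degree by small amounts.

\begin{lm}\label{lm:degree}
Let $V_1$ and $V_2$ be linear systems of degrees $d_1$ and $d_2$ on a curve $X$. Suppose that $V_1$ is very ample and that $V_2$ separates $n$ points. Then for $0\le j\le\dim V_1-2$ there is a linear system of degree $d_1+d_2-j$ on $X$ that separates $n$ points.
\end{lm}
\begin{proof}
By the general position theorem \cite[III.1]{acgh}, a general divisor of $V_1$ consists of distinct smooth points in linearly general position. Hence the sections vanishing at $j$ of them have exactly these points as their base scheme. Removing it, we get a system of degree $d_1-j$ without base points. Its product with $V_2$ separates $n$ points.
\end{proof}

\begin{lm}\label{lm:reembed}
Let $C$ be a Pl\"ucker curve of degree $d_0$ with at least one node, and let $r\ge2$ and $0\le j<r$. Then there is a Pl\"ucker curve of degree $rd_0-j$ with the same genus and the same number of cusps.
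\end{lm}
\begin{proof}
For $j=0$ we apply lemma \ref{lm:proj} to the forms of degree $r$. For $r\ge4$, and for $(r,j)=(3,1)$, we first apply lemma \ref{lm:degree} to the forms of degrees $r-2$ and $2$; the first of these systems has dimension at least $2r-3\ge j+2$.

For $(r,j)=(3,2)$ we use the cubics through a node. They embed the strict transform of $C$ in the del Pezzo surface of degree $8$. This surface is cut out by quadrics, so it contains every line meeting it in length at least $3$. Its only line is the exceptional curve, which meets the strict transform in length $2$. Thus the system separates three points.

For $(r,j)=(2,1)$ we use the conics through a general point $O\in C$, which embed $C$ in the cubic scroll in $\PP^4$. Suppose that a component of a stratum with $\tau\ge3$ has codimension at most $2$. For its general member $s$ the scheme $Z(s)$ then spans a line, on which $s$ vanishes. The scroll is also cut out by quadrics, and its exceptional curve meets $C$ only once, so this line is a ruling. We thus get a family of dimension at least $2$ of conics $R+R'$ with $\tau\ge3$, where $R$ is a line through $O$.

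If $R$ is constant, then $R'$ is a general line, and $\tau(s)\le\tau(R)\le2$. If $R$ varies, then it meets $C$ transversely at smooth points. Since $R'$ also varies, we have $\tau(R')\le1$, and in general $R'\ne R$. Hence $\tau(s)\le\tau(R')+1\le2$. In both cases we have a contradiction, and so lemma \ref{lm:proj} applies.
\end{proof}

We now turn to changing the genus and the number of cusps. For this we use models in $\PP^1\times\PP^1$.

\begin{definition}
Let $Y\subset\PP^1\times\PP^1$ be a curve on which both coordinates $u,y$ are non-constant. A value $c$ of $y$ is {\em simple} if the line $y=c$ avoids the singular points of $Y$, is simply tangent to $Y$ at one point, and is transverse to it elsewhere.
\end{definition}

\begin{lm}\label{lm:pencil}
Let $X$ be nodal-cuspidal, and let $u:X\to\PP^1$ be a non-constant morphism whose differential is non-zero on the Zariski tangent plane at each singular point. Let $y$ be given by a general pencil in a linear system of degree at least $\deg u+2$ that separates four points. Then $(u,y)$ maps $X$ birationally to a nodal-cuspidal curve with the same cusps, on which $y$ has at least four simple values.
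\end{lm}
\begin{proof}
All the conditions below concern the restriction of the pencil to a subscheme of length at most $4$, and thus have the expected codimension.

At the finitely many singular points of $X$ and critical points of $u$, the map $(u,y)$ is a local embedding, and these points are not identified with any others. Pairs and triples of points in a fiber of $u$ depend on one parameter, while a tangency of two branches or a triple point imposes two conditions. Thus the new singularities are nodes.

The function $y$ is unramified on the branches of the nodes of $X$, and simply ramified at the cusps. The number of its other critical points is
$$
 2g-2+2\deg y-\kappa\ \ge\ 2(\deg y-\deg u)\ \ge\ 4,
$$
because $u$ is also ramified at all the cusps. For such a critical point, each of the following imposes two conditions on one parameter: being degenerate, lying in the same fiber of $y$ as a singular point of $X$, or mapping to a new node. Lying in the same fiber as another critical point, or as a new node formed by two other points, imposes three conditions on two parameters. Thus all these critical points give distinct simple values.
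\end{proof}

\begin{lm}\label{lm:base}
Let $Y\subset\PP^1\times\PP^1$ be a nodal-cuspidal curve with coordinates $u,y$, of genus $g$, with $\kappa$ cusps, on which $y$ has at least four simple values. Let $m,j,j'$ be non-negative integers with $j+2j'\le2m-5$. Then there is a rational function $\varphi$ of degree $m$ such that
$$
 Y':=\{(u,v):\ (u,\varphi(v))\in Y\}
$$
is an irreducible nodal-cuspidal curve, whose genus and number of cusps are given by
\begin{equation}\label{base}
 g'-1=m(g-1)+(m-1)\deg y-j-j',\qquad \kappa'=m\kappa+j'.
\end{equation}
The coordinates $u,v$ on $Y'$ have degrees $m\deg u$ and $\deg y$.
\end{lm}
\begin{proof}
We construct the monodromy of $\varphi$. Give a transposition weight $1$ and a $3$-cycle weight $2$. Distribute $j$ transpositions and $j'$ three-cycles into two lists, each of weight at most $m-2$. Then add auxiliary transpositions at the beginning of each list to make its weight $m-1$.

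We realize each list by cycles on successive intervals of $\{1,\dots,m\}$, with neighboring intervals sharing an endpoint. The product of these cycles, in any order, is an $m$-cycle. The cycles in odd positions are disjoint, and so are those in even positions. Thus the non-auxiliary cycles of each list can be collected into two permutations, each a product of disjoint cycles. We order the factors from the first list so that the auxiliary transposition $(12)$ acts last. Their product then sends $1$ to $2$, and together with $(12)$ it generates $S_m$. Finally we conjugate the second list so that the two products are mutually inverse.

The Riemann existence theorem gives a connected cover $\varphi$ with this monodromy. It has genus zero, as the total weight is $2m-2$. We place the four collected permutations at four simple values of $y$, and the auxiliary transpositions at general values.

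The loops around these general values act trivially on a fiber of $y$, while the normal subgroup that they generate acts on a fiber of $\varphi$ as $S_m$. Thus the monodromy is transitive on the product of the two fibers, and $Y'$ is irreducible.

Every singular point of $Y$ gives $m$ singular points of $Y'$ of the same type. The only other singularities lie over the points of tangency of the simple values. There $Y$ has local equation $y=u^2$, so a transposition gives the node $v^2=u^2$, and a $3$-cycle gives the cusp $v^3=u^2$. Formula \eqref{base} now follows by comparing the arithmetic genera $(\deg u-1)(\deg y-1)$ and $(m\deg u-1)(\deg y-1)$.
\end{proof}

\section{Curves with almost $2g$ cusps}
We first construct a rational curve on which two logarithmic differentials share all but one of their zeroes. For $h\ge1$ let $S:=\{\pm1,\dots,\pm2h\}$. Put $e_i:=1$ for $|i|\le h$ and $e_i:=-1$ for $|i|>h$, and consider
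\begin{equation}\label{horn}
 x(z):=\prod_{i\in S}(z-i)^{e_i},\qquad y(z):=\prod_{i\in S}(z-i)^{ie_i}.
\end{equation}
Since $\sum e_i=\sum ie_i=0$, this defines a map $\PP^1\setminus S\to(\CC^*)^2$, and
\begin{equation}\label{gauss}
 d\log y=z\,d\log x .
\end{equation}
We have $\deg x=2h$ and $\deg y=h(2h+1)$. Since $\sum i^2e_i\ne0$, the map is an immersion at $z=\infty$, and the numerator of $x'/x=\sum e_i/(z-i)$ has degree $4h-3$. This function has a real zero between any two consecutive poles with equal residues, and there are $4h-3$ such intervals. So its finite zeroes are all simple. At such a zero $z_0$, by \eqref{gauss}, the differentials of $\log x$ and of $\log y-z_0\log x$ vanish to orders $1$ and $2$. Thus the map has $4h-3$ cuspidal branches, and is an immersion elsewhere.

\begin{definition}
We denote by $\Gamma_{m,m'}$ the smooth curve obtained by adjoining to $\CC(z)$ the roots $\xi=x^{1/m}$ and $\eta=y^{1/m'}$.
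\end{definition}
The vectors $e_i(1,i)$ generate $\ZZ^2$, so this cover has degree $mm'$. It is unramified outside $S$. By \eqref{gauss} the map $(\xi,\eta)$ is birational onto its image, which has $(4h-3)mm'$ cuspidal branches in $(\CC^*)^2$. We have
\begin{equation}\label{degrees}
 \deg\xi=2hm',\qquad \deg\eta=h(2h+1)m .
\end{equation}

\begin{prop}\label{prop:seed}
For every $h\ge2$ there is a nodal-cuspidal plane curve whose degree $\ell$, genus $g_0$ and number of cusps $\kappa_0$ satisfy
$$
 \ell\le133h^6,\qquad h^7\le g_0-1\le2h^7,\qquad 0\le\kappa_0-(2g_0-2)\le2\ell .
$$
\end{prop}
\begin{proof}
Take $m=m'=h^3$. There are $m$ points of $\Gamma_{m,m}$ over each $i\in S$. At each of them $\xi^{\pm1}$ is a local coordinate. The function $\eta/\xi^i$ takes distinct finite non-zero values at these $m$ points, while it is $0$ or $\infty$ over the rest of $S$. The genus of $\Gamma_{m,m}$ is given by
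$$
 2g_0-2=(4h-2)m^2-4hm,
$$
which is in the stated range.

Let $X$ be the image of $\Gamma_{m,m}$ in $(\PP^1)^{4h+2}$ under $\xi$, $\eta$ and all the $\eta/\xi^i$. By the above, $X$ is smooth at the points over $S$. The rest of $X$ is the image of $(\xi,\eta)$ in $(\CC^*)^2$. There a point of $\Gamma_{m,m}$ is determined by $(\xi,\eta,z)$, and by \eqref{gauss} the value of $z$ is determined by the tangent of the branch. Thus $X$ has transverse branches.

By \eqref{degrees} the degree of $X$ in the Segre embedding is at most $2hm+3h^2m+4h\cdot7h^2m\le33h^6$. Applying lemma \ref{lm:proj} to the quadrics, we get a plane curve of degree $D\le66h^6$, with $(4h-3)m^2$ cuspidal branches, whose dual is nodal-cuspidal. This dual is the required curve. Indeed, by \eqref{plucker} its degree is $\ell=m^2-4hm+2D$, which lies between $2D$ and $133h^6$, and it has $2g_0-2+2\ell-D$ cusps.
\end{proof}

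We now apply lemma \ref{lm:base} twice. In between we replace one of the coordinates by a function of suitable degree $b$. The choice of $b$ sets the ratio of the genus to the number of cusps, and the parameters $j,j'$ absorb the remainders.

\begin{proof}[Proof of theorem \ref{thm:core}]
All the implied constants below are absolute. We choose a large constant $M_1$, and then $M_0$ large in terms of $M_1$.

If $g<M_1k^{28}$, then $d\ge6g+6$. Take any curve of genus $g$ whose singularities are $\kappa$ cusps. Its arithmetic genus is at most $3g+2$, so by Riemann-Roch a complete linear system of degree $d$ separates three points, and lemma \ref{lm:proj} applies. From now on we assume that $g\ge M_1k^{28}$. In particular $\kappa\le(2-\frac1{2k})g$.

\smallskip
{\em Step 1: the degrees of the base changes.} If $\kappa<10\sqrt g$, put $\kappa_1:=0$ and $m:=\lceil100\sqrt g\rceil$. Otherwise put $\kappa_1:=\lfloor\kappa/(10\sqrt g)\rfloor$ and $m:=\lfloor\kappa/\kappa_1\rfloor$. In both cases
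$$
 9\sqrt g\le m\le101\sqrt g,\qquad \kappa=m\kappa_1+j',\qquad 0\le j'\le m/10 .
$$
We next choose a plane curve $X_0$, of degree $\ell$ and genus $g_0$, with $\kappa_0$ cusps. If $\kappa_1\le g/(400m)$, we take a smooth cubic and put $m_1:=\lfloor g/(30m)\rfloor$. Otherwise we take the curve of proposition \ref{prop:seed} for $h=\lceil6000k\rceil$, and put $m_1:=\lfloor\kappa_1/\kappa_0\rfloor$.

In both cases $\ell=O(k^6)$, $\kappa_0=O(k^7)$ and $\sqrt g/m_1=O(k^7)$. Since $M_1$ is large, we get $m_1\ge20\ell$ and
$$
 \kappa_1=m_1\kappa_0+j_1',\qquad 0\le j_1'\le m_1/10 .
$$
Moreover,
\begin{equation}\label{room}
 mm_1(g_0-1+10\ell)\le g .
\end{equation}
For the cubic this is the definition of $m_1$. For the other curve it follows from $mm_1\kappa_0\le\kappa$, because our choice of $h$ gives
$$
 \left(2-\frac1{2k}\right)(g_0-1+10\ell)\le2g_0-2\le\kappa_0 .
$$

\smallskip
{\em Step 2: the remaining parameters.} Put $a:=3\ell$ and
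$$
 H:=m_1(g_0-1)+(m_1-1)a-j_1',\qquad B:=\frac{g-1+j'-mH}{m-1}.
$$
From \eqref{room} and $H\ge0$ we get $5m_1\ell\le B\le\sqrt g$. Let
$$
 D:=d-3ma,\qquad r:=\lfloor D/B\rfloor,\qquad b:=\lceil D/r\rceil .
$$
Since $M_0$ is large, we have $r\ge\max(3,2B/m_1)$. It follows that
\begin{equation}\label{choiceb}
 B\le b\le B+m_1,\qquad d=3ma+rb-i\quad\text{with}\quad 0\le i<r .
\end{equation}
The number $(m-1)(b-B)$ is an integer between $0$ and $mm_1$. We write it as $mj_1+j$, with $0\le j<m$ and $0\le j_1\le m_1$. By the definition of $B$ this means that
\begin{equation}\label{genus}
 g-1=m(H-j_1)+(m-1)b-j-j' .
\end{equation}
Note that $j_1+2j_1'\le2m_1-5$ and $j+2j'\le2m-5$.

\smallskip
{\em Step 3: the construction.} Let $u_0$ be a general linear projection of $X_0$ to $\PP^1$. Lemma \ref{lm:pencil}, applied to the cubics, gives a model of $X_0$ with coordinates of degrees $\ell$ and $a$. We apply lemma \ref{lm:base} to it with parameters $m_1,j_1,j_1'$. The result is a curve $Y_1$ of genus $H-j_1+1$, with $\kappa_1$ cusps, and with coordinates $u_0,u$ of degrees $m_1\ell$ and $a$.

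Since $b\ge5m_1\ell\ge4m_1\ell+(a+3)a$, we can write
$$
 b=4m_1\ell+(t+3)a-i_1,\qquad t\ge a,\quad 0\le i_1<a .
$$
On $Y_1$ the forms of bidegree $(1,t)$ in $u_0,u$ span a space of dimension at least $t+1\ge i_1+2$, and the forms of bidegree $(3,3)$ separate four points. By lemma \ref{lm:degree} there is a system of degree $b$ separating four points. Lemma \ref{lm:pencil} now gives a model of $Y_1$ with coordinates $u,y$ of degrees $a$ and $b$.

We apply lemma \ref{lm:base} to this model with parameters $m,j,j'$. By \eqref{genus} the resulting curve $Y_2$ has genus $g$, and it has $\kappa$ cusps. Its coordinates $u,v$ have degrees $ma$ and $b$. On $Y_2$ the forms of bidegree $(1,r-2)$ span a space of dimension $2r-2\ge i+2$, and those of bidegree $(2,2)$ separate three points. By \eqref{choiceb} and lemma \ref{lm:degree} there is a system of degree $d$ on $Y_2$ separating three points. Lemma \ref{lm:proj} then gives the required Pl\"ucker curve.
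\end{proof}

\section{The existence problem and the maximal number of cusps}
Theorem \ref{thm:core} only produces curves whose class is roughly twice the degree or more. To reach the other ratios we alternate duality with lemma \ref{lm:reembed}.

\begin{proof}[Proof of main theorem \ref{thm:main}]
Put $k:=1+g/(d+d^*)$. We first treat the range
\begin{equation}\label{special}
 d+d^*\le2g+1,
\end{equation}
which contains all the triples of negative virtual dimension. In this range the numbers \eqref{plucker} are automatically non-negative. By duality we may assume that $d<d^*$.

Call a sequence of such triples {\em large} if
$$
 \frac{\min(d,d^*-d)}{k^{14}\sqrt{g+1}}\to\infty .
$$
Call $t\in[1,\infty]$ {\em good} if in every large sequence with $d^*/d\to t$ all but finitely many terms are realized. If no constant $M$ worked in the range \eqref{special}, there would be a large sequence with convergent $d^*/d$ and no realized terms. So it suffices to show that every $t$ is good. The inequalities below are meant for all but finitely many terms.

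\smallskip
{\em The case $t>2$.} For some constant $0<c\le1$ we have
$$
 2g-2-\kappa=d^*-2d\ge c(d+d^*)\ge cg/k .
$$
Thus theorem \ref{thm:core} applies with $k/c$ in place of $k$.

\smallskip
{\em The case $t=2$.} Here $\nu:=2g-2-\kappa=o(d)$, and $d\le g$. Put $r:=2400$. Let $n$ be the least integer such that $n\equiv1-g\pmod 8$ and $144rn\ge d$. Define integers $g_1,\kappa_1,a,e$ by
$$
 g-1=8(g_1-1)+7n,\qquad \kappa=8\kappa_1+a,\qquad 0\le a\le7,
$$
$$
 e:=2g_1-2+2n-\kappa_1=\frac{2n+\nu+a}8 .
$$
Then $n$ is comparable to $d$, we have $n\le g/1000$, and $e/n\to1/4$. The number $2g_1-2+2e-n$ lies between $0$ and $2g_1-n/3$. So theorem \ref{thm:core}, with a constant multiple of $k$, realizes the triple $(e,n,g_1)$. The dual curve $Y$ has degree $n$, genus $g_1$, and $\kappa_1$ cusps.

Let $x$ be a ratio of two general linear forms, and let $X\subset Y\times\PP^1$ be given by $u^8=x$. This is a nodal-cuspidal curve of genus $g$ with $8\kappa_1$ cusps, and its degree in the Segre embedding is $9n$. Choose $a$ smooth points of $X$, and a form $s_0$ of degree $16$ not vanishing at them. Consider the forms $s$ of degree $16$ such that $d(s/s_0)$ vanishes at these points. Since the forms of degree $16$ separate $2a+2$ points, this subsystem embeds the curve $X'$ obtained by turning the chosen points into cusps.

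The curve $X'$ has genus $g$, degree $144n$, and $\kappa$ cusps. We have $d=144rn-j$ with $0\le j<1152r$. By projecting $X'$ to a plane we see that the forms of degree $r-2$ on it span a space of dimension at least $r(r-1)/2\ge j+2$. We apply lemma \ref{lm:degree} to these forms and to the quadrics, and conclude by lemma \ref{lm:proj}.

\smallskip
{\em The case $1\le t<2$.} For a fixed $r\ge2$ put
$$
 d_0:=\lceil d/r\rceil,\qquad d_0^*:=d^*-2(d-d_0).
$$
The triple $(d_0,d_0^*,g)$ has the same value of $\kappa$ and satisfies \eqref{special}. Suppose that it is realized. The corresponding curve has a node, because $d_0^2/g\to\infty$, and so by lemma \ref{lm:reembed} the triple $(d,d^*,g)$ is realized as well.

We have $d_0^*/d_0\to t_0:=r(t-2)+2$. If $0<t_0<1$, then the sequence $(d_0^*,d_0,g)$ is large. The same is true for $t=1$ and $r=2$, where $t_0=0$, because then $d_0^*\ge d^*-d$. In these cases $t$ is therefore good provided that $1/t_0$ is.

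We already know that $[2,\infty]$ consists of good values. Hence $t=1$ is good, and so are all the points of the intervals
$$
 \left(2-\frac2r,\ 2-\frac3{2r}\right],\qquad r\ge2 .
$$
The union of these intervals is $(1,\frac54]\cup(\frac43,2)$. Finally, for $t\in(\frac54,\frac43]$ and $r=2$ we get $1/t_0\in[\frac32,2)$, which has just been shown to be good. This proves the theorem in the range \eqref{special}.

\smallskip
It remains to consider $d+d^*\ge2g+2$, and now we assume that $d>d^*$. Here we use the classical theorem on the independence of singularities \cite[Ch.~VIII]{zar}, \cite{grka}: {\em if a nodal-cuspidal plane curve of degree $d$ has $\kappa<3d$ cusps, then any deformations of its singular points are simultaneously induced by a deformation of the curve, and its equisingular family is smooth of dimension $3d+g-1-\kappa$.}

Let $M_2$ be at least $M_0$, and at least $2^{14}$ times the constant found for the range \eqref{special}. Take $M\ge16M_2$, and put
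$$
 e:=\max\left(2g+1-d,\ \left\lceil\frac{d-2g+2}2\right\rceil,\ \left\lceil M_2\sqrt{g+1}\right\rceil\right).
$$
Then $e\le d^*$, and we claim that $(d,e,g)$ is realized. If $e=2g+1-d$, this was proved above. Otherwise consider $\kappa':=2g-2+2e-d\ge0$. If $e$ equals the second term of the maximum, then $\kappa'\le1$. If it equals the third, then $d\ge8e$ and $d+e\ge2g+1$, which gives $\kappa'\le g$. In either case theorem \ref{thm:core} with $k=1$ realizes $(e,d,g)$.

A curve realizing $(d,e,g)$ has $\kappa+d^*-e<3d$ cusps. We deform $d^*-e$ of them to nodes, keeping the other singular points. This deformation admits a simultaneous normalization, so we obtain an irreducible nodal-cuspidal curve of degree $d$, genus $g$ and class $d^*$.

Let $C$ be a general curve in the same component of the equisingular family. We need to show that no line has $\tau\ge3$. Let $f$ and $f^\vee$ be the maps of $\widetilde C$ to the plane and to the dual plane. Let $N$ be the tensor product of the two pullbacks of $\calO(1)$, which has degree $d+d^*$. A tangent vector to the equisingular family gives a section $\sigma=\langle f^\vee,\dot f\rangle$ of $N$. If $F$ is the equation of $C$, then $\dot F(f)=-\langle dF(f),\dot f\rangle$, so $\sigma=0$ only for the zero tangent vector. Since $h^0(N)=d+d^*+1-g$ is the dimension of the family, every section of $N$ arises in this way.

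Suppose that a line $\lambda$ has $\tau\ge3$. As $C$ is general, $\lambda$ and its points of tangency $q$ can be moved holomorphically with $C$, keeping the orders of contact. Use a local coordinate $t$ centered at the moving point $q$, and normalize $f^\vee$ so that $f^\vee=\lambda+O(t^{\beta_q})$. Differentiating the condition of contact gives
$$
 \sigma=-\langle\dot\lambda,f\rangle+O(t^{\beta_q}).
$$
Thus the restriction of $H^0(N)$ to the divisor $\sum\beta_q\,q$, of degree at least $3$, has rank at most $2$. This is impossible, because $\deg N\ge2g+2$. Hence $C$ is a Pl\"ucker curve.
\end{proof}

Pl\"ucker's formulas allow the genus to be quadratic in $d$ when $d^*$ is comparable to $d$. We now show that this does not happen. The argument adapts the one used by Ellenberg, Solymosi and Zahl \cite{esz} to count tangencies in an arrangement of curves.

\begin{prop}\label{prop:upper}
If a plane curve of degree $d\ge2$ and class $d^*$, with arbitrary singularities, has $\kappa$ branches that are cusps, then
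$$
 \kappa^2\le\frac{27}2\,d^2d^* .
$$
In particular, a nodal-cuspidal plane curve has genus $g<3d\sqrt{d^*}$.
\end{prop}
\begin{proof}
Let $a:=\lfloor\sqrt{6d^*}\rfloor$. If $a\ge d$, the claim follows from $\kappa<d^2/2$. Otherwise put $b:=\lfloor ad/(2d^*)\rfloor$, choose general affine coordinates, and let $p:=dy/dx$.

The polynomials $F(x,y,p)$ of degree at most $a$ in $x,y$ and at most $b$ in $p$ form a space of dimension greater than $3d^*(b+1)\ge ad+bd^*+1$. On $\widetilde C$ their poles are bounded by a fixed divisor of degree $ad+bd^*$. So some non-zero $F$ vanishes on $\widetilde C$, and we take one of least degree in $p$. It does involve $p$, since $a<d$, and thus $F_p$ does not vanish identically on $\widetilde C$.

At a cusp $dx$ and $dy$ vanish, while $dp$ does not. The identity $F_xdx+F_ydy+F_pdp=0$ then shows that $F_p$ vanishes at every cusp. Hence $\kappa\le ad+(b-1)d^*\le\frac32ad$, as claimed. The bound on the genus follows from \eqref{plucker} and $d^*<d^2$.
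\end{proof}

Let $K(d,g)$ be the maximal number of cusps of a nodal-cuspidal plane curve of degree $d$ and genus $g$. The inequalities $d^*\ge0$ and $\kappa^*\ge0$ give the classical bounds \cite{lef}, \cite{kul}
$$
 K(d,g)\le P(d,g):=\min\left(2g+2d,\ 3g+\tfrac32d\right).
$$

\begin{cor}\label{cor:max}
Along a sequence of pairs with $d\to\infty$ and $0\le g\le\binom{d-1}2$, the ratio $K(d,g)/P(d,g)$ tends to $1$ if and only if $g/d^2\to0$.
\end{cor}
\begin{proof}
Suppose that $g/d^2\to0$. Passing to subsequences, we may assume that either $d/g\to0$, or $d\ge\varepsilon g$ for a fixed $0<\varepsilon\le1$. In the first case $P(d,g)\sim2g$, and we apply theorem \ref{thm:core} with arbitrarily large fixed $k$. In the second case put $k:=2/\varepsilon$ and
$$
 d^*:=\max\left(\left\lceil\frac{d-2g+2}2\right\rceil,\ \left\lceil M_0k^{14}\sqrt{g+1}\right\rceil\right).
$$
For large $d$ we have $0\le\kappa^*\le\max(1,2g-d/2)$, so theorem \ref{thm:core} realizes $(d^*,d,g)$. The dual curve has $2g-2+2d-d^*=P(d,g)-o(d)$ cusps.

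Conversely, suppose that the ratio tends to $1$, while $g\ge cd^2$ along a subsequence, for some $c>0$. Then for large $d$ we have $P(d,g)=2g+2d$ and $K(d,g)\ge cd^2$. By proposition \ref{prop:upper} an extremal curve has class at least $2c^2d^2/27$. But by \eqref{plucker} its class is $P(d,g)-K(d,g)-2=o(d^2)$, a contradiction.
\end{proof}

\begin{rem}
We do not know the true order of growth in proposition \ref{prop:upper}. For $m\ge h$ consider the image of $\Gamma_{m,mh}$ under $(\xi,\eta)$. It has $\kappa\ge(4h-3)m^2h$ cuspidal branches, and $2g-2\le(4h-2)m^2h$. By \eqref{degrees} and \eqref{plucker} it has $d\le5mh^2$ and $d^*\le11m^2h$. Thus
$$
 \kappa\ge\tfrac1{15}(dd^*)^{2/3}.
$$
This is the exponent of the Szemer\'edi-Trotter theorem for $d$ lines and $d^*$ points, and it suggests asking whether $\kappa=O\bigl((dd^*)^{2/3}\bigr)$ for all irreducible plane curves. When the degree and the class are comparable, the correct exponent of $d$ lies between $4/3$ and $3/2$.
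\end{rem}

\end{document}
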